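\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cE}{\mathcal E}
\newcommand{\cA}{\mathcal A}
\newcommand{\bR}{\mathbf R}
\newcommand{\bM}{\mathbf M}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\smin}{\sigma_{\min}}
\newcommand{\nc}[1]{\|#1\|_\chi}
\newcommand{\hs}[1]{\|#1\|_{\mathrm{HS}}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Po}{Po}
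\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The least singular value of the $k$-core of a random graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ferber, Kwan, Sah and Sawhney proved that for $k\ge3$ the $k$-core of $\mathbb G(n,\lambda/n)$ typically has a nonsingular adjacency matrix, and asked for a polynomial lower bound on its least singular value. We determine the order and the limiting distribution of this singular value, for every $k\ge3$ and every constant $\lambda$ above the $k$-core threshold. It has order $1/n$, and after normalisation it has the same limit law as for the Gaussian orthogonal ensemble. In fact the whole eigenvalue process near zero converges to the $\mathrm{Sine}_1$ process. The proof rests on a local law at zero, valid down to the optimal scale, for these irregular graphs of bounded average degree. We then show that the rare vertices of high degree act on the spectrum like Gaussian rows and columns.
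\end{abstract}

\maketitle

\section{Introduction}

Once a random $n\times n$ matrix is known to be invertible, the next question is the size of its least singular value $\smin$. For dense matrices the answer is well understood. Edelman~\cite{Ede} found the limit law for i.i.d.\ Gaussian entries, Rudelson and Vershynin~\cite{RV} established the correct order for general entries, and Tao and Vu~\cite{TV} showed that the limit law is universal. Sharp tail bounds for symmetric matrices are due to Campos, Jenssen, Michelen and Sahasrabudhe~\cite{CJMS}. For the Erd\H os--R\'enyi graph $\mathbb G(n,p)$, Basak and Rudelson~\cite{BR} obtained quantitative bounds down to $p\approx\log n/n$, where isolated vertices appear.

When $p=\lambda/n$, small trees make the adjacency matrix singular, so one passes to the \emph{$k$-core}, the largest subgraph of minimum degree at least $k$. For $k\ge3$ the core is typically empty if $\lambda<\lambda_k$ and of linear size if $\lambda>\lambda_k$, where $\lambda_k=\min_{\theta>0}\theta/\Pr(\Po(\theta)\ge k-1)$~\cite{PSW}. Confirming a conjecture of Vu~\cite{Vu}, Ferber, Kwan, Sah and Sawhney~\cite{FKSS} proved that it is nonsingular with high probability (whp). Glasgow, Kwan, Sah and Sawhney~\cite{GKSS} later found the exact rank of $\mathbb G(n,\lambda/n)$ for $\lambda\ne e$. These arguments concern the rank alone. Integrality of the determinant turns nonsingularity into the bound $\smin\ge e^{-O(n)}$, and a polynomial bound was posed as an open problem in \cite{FKSS}. We solve this problem in a sharp form.

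The answer involves one constant. Given $\theta>0$, let $D$ be a $\Po(\theta)$ variable conditioned to be at least $k$, and let $N$ be a $\Po(\theta)$ variable conditioned to be at least $k-1$. We shall see that the distributional equation
\begin{equation}\label{eq:RDE}
\zeta\overset{d}{=}\frac1{\zeta_1+\dots+\zeta_N}\qquad(\zeta_1,\zeta_2,\dots\text{ independent copies of }\zeta)
\end{equation}
has exactly one solution on $(0,\infty)$ with $\E(\zeta+1/\zeta)<\infty$. Put
\[
\kappa=\E\frac1{\zeta_1+\dots+\zeta_D}\in(0,\infty).
\]

\begin{theorem}\label{thm:main}
Fix $k\ge3$ and $\lambda>\lambda_k$, and let $\theta$ be the largest solution of $\theta=\lambda\Pr(\Po(\theta)\ge k-1)$. Let $V$ be the vertex set and $A$ the adjacency matrix of the $k$-core of $\mathbb G(n,\lambda/n)$. Then for every $t>0$,
\[
\lim_{n\to\infty}\Pr\big(\kappa|V|\,\smin(A)>t\big)=\det(I-\mathsf S_t),
\]
where $\mathsf S_t$ is the operator on $L^2(0,t)$ with kernel $\frac{\sin(x-y)}{\pi(x-y)}+\frac{\sin(x+y)}{\pi(x+y)}$.
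\end{theorem}

The limit is Gaudin's gap probability~\cite{Gau} for the Gaussian orthogonal ensemble (GOE). It equals $1-2t/\pi+O(t^3)$ for small $t$ and tends to zero as $t\to\infty$. So $\smin$ has order exactly $1/n$, and the bound $\smin\ge n^{-\eps}$ considered in \cite{FKSS} holds whp if and only if $\eps>1$.

Theorem~\ref{thm:main} follows from a description of all the eigenvalues near zero. Let $\cK(n,m)$ be the uniform distribution on graphs on $\{1,\dots,n\}$ with $m$ edges and minimum degree at least $k$. Given its numbers of vertices and edges, the $k$-core has this distribution. Every $d>k$ equals $\E D$ for a unique $\theta$.

\begin{theorem}\label{thm:sine}
Fix $k\ge3$ and $\theta>0$, and suppose $2m/n\to\E D$. If $\lambda_1,\dots,\lambda_n$ are the eigenvalues of $G\sim\cK(n,m)$, then $\sum_j\delta_{\kappa n\lambda_j}$ converges in distribution, in the vague topology, to the $\mathrm{Sine}_1$ process of intensity $1/\pi$.
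\end{theorem}

We also obtain the exponential order of the determinant. Let $\mu_\theta$ be the limiting spectral distribution of $\cK(n,m)$, which exists by \cite{BLS}.

\begin{corollary}\label{cor:det}
In the setting of Theorem~\ref{thm:sine}, the adjacency matrix $A$ of $G$ satisfies $\frac1n\log|\det A|\to\int\log|x|\,d\mu_\theta(x)$ in probability, and the integral is finite.
\end{corollary}

The closest earlier results concern random \emph{regular} graphs. He, Huang and Wang~\cite{HHW} and OpenAI~\cite{OAI} recently proved GOE statistics at every bulk energy for every fixed degree at least $3$. Both proofs use the local law of Huang and Yau~\cite{HY} and the entropy method of Backhausz and Szegedy~\cite{BS}, which are results about regular graphs. For $\mathbb G(n,p)$, Henheik and Knowles~\cite{HK} reach $np\ge(\log n)^{2+\eps}$. The $k$-core has random, unbounded degrees, and its local limit is a random tree whose resolvent is not explicit. To our knowledge no local law, and no polynomial bound on $\smin$, was previously available for it. We do not assume that $k$ or $\lambda$ is large.

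\begin{remark}
We identify the limit using a theorem of Bourgade and Huang~\cite{BH}, stated below as Theorem~\ref{thm:BH}. The fact that $\smin$ has order $1/n$ does not depend on that theorem; see Remark~\ref{rem:tight}. We obtain no rate of convergence, and Theorem~\ref{thm:main} does not cover $\lambda=\lambda_k$.
\end{remark}

\subsection*{Notation}
We write $X\lesssim Y$ for $X=O(Y)$. Constants, including those called $C$, may depend on $k$ and $\theta$. The coordinate vector of a vertex $x$ is $\one_x$, and $\|\cdot\|$ and $\hs\cdot$ denote the operator and Hilbert--Schmidt norms. Distances between laws are bounded-Lipschitz distances.

A \emph{Nevanlinna function} is a holomorphic map $f$ from the upper half-plane $\C_+$ to its closure, extended by $f(\bar z)=\overline{f(z)}$. It has the form $a_0+a_1z+\int(\frac1{x-z}-\frac x{1+x^2})\,d\mu(x)$, and we call $\mu$ its measure. We use the following standard facts. One has $|f'(z)|\le\Im f(z)/\Im z$, and hence $|f(z)|\le C_{z,w}|f(w)|$. Families bounded at one point are normal. Locally uniform convergence implies vague convergence of the measures.

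\section{Outline of the proof, and comparison to previous work}

The proof in \cite{FKSS} starts from a subgraph of corank $o(n)$ and restores high-degree vertices one at a time. Each step could cost a constant factor in $\smin$, and there are far too many steps for a polynomial bound. We first reach a situation where only boundedly many singular values are relevant, and use high-degree vertices only then.

\subsection{A local law at zero}
We study $g=(\eta+iA)^{-1}$ for every $\eta\gg1/n$. On a tree its diagonal entries obey a recursion whose limit as $\eta\to0$ is \eqref{eq:RDE}. Section~\ref{sec:cavity} shows that this limit is nondegenerate and has no other integrable solution in the right half-plane. The first fact uses the functional of Bordenave, Lelarge and Salez~\cite{BLS}; see also Coste and Salez~\cite{CS}. The second uses hyperbolic convexity, in the spirit of Froese, Hasler and Spitzer~\cite{FHS}.

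We pass from $\eta$ to $\eta/2$ by local resampling, a technique developed for regular graphs in \cite{BHY,HY}. The difficulty here is that rare vertices have badly behaved resolvent entries, and rare pairs of edges are strongly correlated. Minimum degree $3$ overcomes both problems. A solution of $A\vp\approx0$ can be controlled at a vertex through any one of its branches, so control is lost only when several rare events happen together. This gives uniform integrability of $g_{vv}$, which rules out localised eigenvectors near zero (Sections~\ref{sec:resampling} and~\ref{sec:local}).

\subsection{High-degree vertices as Gaussian rows}
Attaching $T$ new vertices of degree $\Delta$ to random neighbours barely changes the law of the graph. When $\Delta$ is large, uniform integrability makes the new rows look Gaussian to the eigenvectors near zero (Section~\ref{sec:extract}). Their effect is to compress the matrix to a random subspace of codimension $T$, which amounts to $T$ steps of the bead process of Najnudel and Vir\'ag~\cite{NV}. Section~\ref{sec:gauss} shows that as $T\to\infty$ the compression satisfies the GOE loop equations. Unlike \cite{HHW,OAI}, we never need the eigenvectors of the graph to be Gaussian.

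\section{Preliminaries on degree-constrained random graphs}

From now on $k\ge3$ and $\theta>0$ are fixed, and $2m/n\to d:=\E D$. Note that $\Pr(N=j)=(j+1)\Pr(D=j+1)/d$, and that $N\ge2$.

One can sample $\cK(n,m)$ as follows (see \cite{AFP,CW}). Choose independent truncated Poisson degrees $d_v\ge k$ of mean $2m/n$, conditioned to sum to $2m$. Give each vertex $v$ a set of $d_v$ half-edges, and take a uniformly random perfect matching of the half-edges (a \emph{configuration}). Finally, condition on the resulting multigraph being simple. The first conditioning has probability $\Omega(n^{-1/2})$, so by Chebyshev's inequality, whp
\begin{equation}\label{eq:deg}
\text{the empirical law of the $d_v$ tends to the law of $D$,}\qquad\text{and}\qquad\frac1n\sum_ve^{d_v}\le C.
\end{equation}
Under \eqref{eq:deg} the configuration is simple with probability $\Omega(1)$~\cite{Jan}. It also converges locally in probability to the Galton--Watson tree with offspring law $D$ at the root and $N$ elsewhere. It therefore suffices to prove whp statements for configurations with a fixed degree sequence satisfying \eqref{eq:deg}.

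\begin{lemma}\label{lem:insert}
Fix $T\ge1$ and $\Delta\ge k$. Take $H\sim\cK(n-T,m-T\Delta)$, add $T$ new vertices, and join each to $\Delta$ independent uniformly random vertices of $H$. After a random relabelling, the result is at total variation distance $o(1)$ from $\cK(n,m)$.
\end{lemma}

\begin{proof}
Call a $T$-tuple of vertices \emph{admissible} if they have degree $\Delta$, all their neighbours have degree greater than $k$, and their pairwise distances are at least $3$. Whp the $T\Delta$ chosen neighbours are distinct. On this event the construction yields a uniformly random pair consisting of a graph in the support of $\cK(n,m)$ and an admissible tuple. So it yields $\cK(n,m)$ biased by the number $Y\le n^T$ of admissible tuples. By local convergence, $Y/n^T$ tends in probability to a positive constant. Hence $Y/\E Y\to1$ in $L^1$.
\end{proof}

\section{The cavity equation at zero}\label{sec:cavity}

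Let $\HH=\{\zeta:\Re\zeta>0\}$ and $\ell(\zeta)=(1+|\zeta|^2)/\Re\zeta$. The function $\ell$ is strictly convex on $\HH$, has compact sublevel sets, and satisfies $\ell(1/\zeta)=\ell(\zeta)$. For a law $\nu$ on $\HH$, let $\Phi\nu$ be the law of $1/(\zeta_1+\dots+\zeta_N)$ with independent $\zeta_i\sim\nu$.

For $\eta>0$, let $\nu_\eta$ be the law of the root entry of $(\eta+iA)^{-1}$ on the Galton--Watson tree with offspring law $N$. It is supported on $(0,\infty)$ and solves $\zeta\overset d=1/(\eta+\zeta_1+\dots+\zeta_N)$. For $\eta$ in a compact subset of $(0,\infty)$, local convergence of graphs implies convergence of the resolvent entries near the root. See \cite{BLS} for these facts.

\begin{lemma}\label{lem:tight}
The laws $\nu_\eta$, $0<\eta\le1$, are tight on $(0,\infty)$.
\end{lemma}

\begin{proof}
Let $\eta\to0$ along a sequence on which $\nu_\eta$ converges on $[0,\infty]$, and let $a$ and $b$ be the masses of the limit at $\infty$ and $0$. Put $f(x)=\E x^D$ and $h(x)=\E x^N=f'(x)/d$. The recursion gives $a=h(b)$ and $b=1-h(1-a)$.

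For independent $\zeta_1,\dots,\zeta_D\sim\nu_\eta$ put
\[
\zeta_i'=\frac1{\eta+\sum_{j\ne i}\zeta_j},\qquad x_i=\frac{\zeta_i}{\eta+\sum_j\zeta_j}=\frac{\zeta_i\zeta_i'}{1+\zeta_i\zeta_i'}.
\]
After size-biasing $D$, the pair $(\zeta_i,\zeta_i')$ has law $\nu_\eta\otimes\nu_\eta$. Hence for $t>1$,
\[
\E\sum_ix_i\one\{\zeta_i>t,\ \zeta_i'<1/t\}=\E\sum_ix_i\one\{\zeta_i'>t,\ \zeta_i<1/t\}.
\]
Realise the convergence almost surely. If at least two of the $\zeta_i$ tend to infinity, the left sum tends to $1$. The right sum is at most $1$, and it vanishes unless every $\zeta_j<1/t$. Letting $\eta\to0$ and then $t\to\infty$ gives $1-f(1-a)-af'(1-a)\le f(b)$. In other words $M(a)\ge0$, where
\[
M(x)=f(1-h(1-x))+f(1-x)+xf'(1-x)-1.
\]

Let $\Psi(x)=h(1-h(1-x))$, so that $\Psi(a)=a$. We have $M(0)=0$ and $M'(x)=d\,h'(1-x)(\Psi(x)-x)$. The function $h'$ is a multiple of an iterated antiderivative of $e^{\theta x}$, so it is increasing and log-concave. As $1-h(1-x)$ is concave, $\Psi'(x)=h'(1-h(1-x))h'(1-x)$ is log-concave. It vanishes at $0$ and $1$, because $N\ge2$. Thus $\Psi(x)-x$, which vanishes at $0$ and $1$, has exactly one zero $x_0\in(0,1)$ and is negative on $(0,x_0)$. It follows that $M(x_0)<0$, so $a\ne x_0$. Also $a=1$ would force $b=1$, which is absurd. Hence $a=b=0$.
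\end{proof}

\begin{lemma}\label{lem:unique}
Let $\nu_*$ and $\nu$ be fixed points of $\Phi$ under which $\ell$ is integrable. If $\nu_*$ is supported on $(0,\infty)$, then $\nu=\nu_*$.
\end{lemma}

\begin{proof}
Running the recursion on pairs, with the same $N$, defines a continuous self-map of the compact convex set of couplings of $\nu_*$ and $\nu$. By the Schauder--Tychonoff theorem it has a fixed point. Let $(\xi_i,\xi_iw_i)$, $i\ge0$, be independent samples from this coupling, with $\xi_i\sim\nu_*$. Put $S=\xi_1+\dots+\xi_N$ and $w=S/\sum_{i=1}^N\xi_iw_i$. Then $(1/S,w)$ has the law of $(\xi_0,w_0)$, and
\begin{equation}\label{eq:jensen}
\ell(w)=\ell\Big(\sum_{i=1}^N\frac{\xi_i}Sw_i\Big)\le\sum_{i=1}^N\frac{\xi_i}S\,\ell(w_i).
\end{equation}
Let $\psi(t)=\E[t\xi_0/(1+t\xi_0)^2]>0$. Since $\psi(t)\max(t,1/t)\le\E\ell(\xi_0)$, the quantity $\E[\psi(\xi_0)\ell(w_0)]$ is finite. Exchanging the indices $0$ and $i$ gives
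\[
\E\Big[\psi(1/S)\sum_{i=1}^N\frac{\xi_i}S\ell(w_i)\Big]
=\E\sum_{i=1}^N\frac{\xi_0\xi_i\,\ell(w_i)}{(\xi_0+S)^2}
=\E\frac{\xi_0S\,\ell(w_0)}{(\xi_0+S)^2}=\E[\psi(\xi_0)\ell(w_0)].
\]
The last expression equals $\E[\psi(1/S)\ell(w)]$, so \eqref{eq:jensen} is almost surely an equality. By strict convexity $w_1=w_2$. These variables are independent, so they equal a constant in $\HH$. That constant is its own reciprocal, and hence is $1$.
\end{proof}

\section{Resampling}\label{sec:resampling}

In this section and the next, $G$ is a random configuration satisfying \eqref{eq:deg}, and $A$ is its adjacency matrix (a loop contributes $2$). We take $0<\eta\le1$ and assume that $K=n\eta$ exceeds a large constant. Put
\[
g=g_\eta=(\eta+iA)^{-1},\qquad\cE(\vp)=\eta\|\vp\|^2=\Re\langle\vp,(\eta+iA)\vp\rangle.
\]
We call $(\eta+iA)\vp$ the \emph{source} of $\vp$ in $G$. By \eqref{eq:deg}, the fraction of half-edges at vertices of degree greater than $L$ is $O(e^{-L/2})$.

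A \emph{directed edge} $e=(x,y)$ is a half-edge at $x$ together with its partner at $y$. Let $E$ be the $n\times2$ matrix with columns $\one_x,\one_y$, and let $B_e=E^TgE$. Let $Z_e$ be the corresponding block for $G-e$, and let $\zeta_e=(Z_e)_{11}$. With $W=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$, the vector $gEc$ has values $B_ec$ on $e$, and its source in $G-e$ is $E(c-iWB_ec)$. So $Z_e=(B_e^{-1}-iW)^{-1}$ unless $e$ is a loop. Let $\Gamma_e$ be the least $t$ for which the equivalent inequalities
\begin{equation}\label{eq:Gamma}
|c|^2+|Z_ec|^2\le t\Re\langle c,Z_ec\rangle,\qquad|c-iWB_ec|^2+|B_ec|^2\le t\Re\langle c,B_ec\rangle
\end{equation}
hold for all $c\in\C^2$. Loops have $\Gamma_e=\infty$. It is immediate that
\[
\|Z_e\|,\ \ell(\zeta_e),\ |g_{xx}|\le\Gamma_e\qquad\text{and}\qquad\Re B_e\ge1/(2\Gamma_e).
\]
If $Z_e$ is diagonal, $\Gamma_e$ is the larger of the values of $\ell$ at its diagonal entries. Let $q_t(G)$ be the fraction of directed edges with $\Gamma_e>t$.

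\begin{lemma}\label{lem:stable}
\begin{enumerate}
\item Replacing $\eta$ by $\eta/2$ multiplies $\Gamma_e$ by at most $5$.
\item Let $F$ be $L$-Lipschitz with $L\ge1$ and $|F|\le1$. Changing $b$ edges of the configuration changes the averages of $F(B_e)$ and of $F(g_{vv})$ by $O(Lb\log K/K)$.
\item For $t\ge2$ there is a $100t$-Lipschitz function $F_t$ with $\one\{\Gamma_e>2t\}\le F_t(B_e)\le\one\{\Gamma_e>t\}$. In particular, if $G$ and $G'$ differ in $b$ edges then $q_{2t}(G')\le q_t(G)+O(tb\log K/K)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), work in $G-e$. Let $\vp=g_\eta Ec$, $\vp'=g_{\eta/2}Ec$ and $\cE'=\frac\eta2\|\vp'\|^2$. Then $\cE(\vp)\le2\cE'$. Also $\vp'-\vp=\frac\eta2g_\eta\vp'$, so $|E^T(\vp'-\vp)|^2\le\Gamma_e\cE'/2$. Hence $|c|^2+|E^T\vp'|^2\le5\Gamma_e\cE'$.

For (2), the change $Q$ in $g$ has rank $O(b)$ and norm at most $2/\eta$. So $u_x=|Q|_{xx}+|Q^*|_{xx}$ has sum $O(b/\eta)$, and $|Q_{xy}|\le u_x+u_y$. Discard the changed edges and the edges that meet a vertex of degree greater than $2\log K$, and sum over the rest.

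For (3), the left side of the second inequality in \eqref{eq:Gamma} is at least $|c|^2/2$. So if it holds with parameter $t$, it holds with parameter $2t$ after perturbing $B_e$ by $1/(100t)$. Take $F_t=\min(1,100t\operatorname{dist}(\cdot,\{\Gamma\le t\}))$.
\end{proof}

The next lemma says that a random edge hardly notices sources placed elsewhere. For a nonempty vertex set $S$, let $\Pi_S$ be the orthogonal projection onto the span of the vectors $g\one_w$, $w\in S$. Put
\[
\omega(e,S)^2=\eta\hs{\Pi_SgE}^2+\eta^{-1}\hs{\Pi_SE}^2.
\]

\begin{lemma}\label{lem:decouple}
\begin{enumerate}
\item For fixed $G,S$ and uniformly random $e$, we have $\Pr(\omega(e,S)>\eps)\lesssim|S|\log K/(K\eps^2)$ for $0<\eps\le1$.
\item Suppose $e=(x,y)$ satisfies $\Gamma_e\le t$ and $\omega:=\omega(e,S)\le(8t)^{-1/2}$. Then $x,y\notin S$. Let $\vp$ have source supported on $S\cup\{x,y\}$. Let $p\in\C^2$ list its values at $x,y$, and let $c\in\C^2$ list the values at $x,y$ of its source in $G-e$. Then
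\[
|p|^2+|c|^2\lesssim t\,\cE(\vp),\qquad|p-Z_ec|\lesssim t\omega\,\cE(\vp)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\sum_x(\eta\|\Pi_Sg\one_x\|^2+\eta^{-1}\|\Pi_S\one_x\|^2)\le2|S|/\eta$. Discarding degrees greater than $2\log K$ and applying Markov's inequality proves (1).

If $x$ or $y$ were in $S$, then $\omega^2\ge1/(2t)$, which is false. Write $\vp=\vp_0+\vp_1$ with $\vp_0=gEc_0$ and $\vp_1=\Pi_S\vp_1$. Then
\begin{equation}\label{eq:angle}
\cE(\Pi_S\vp_0)\le\omega^2|c_0|^2\le2t\omega^2\cE(\vp_0).
\end{equation}
As $(I-\Pi_S)\vp=(I-\Pi_S)\vp_0$, both $\cE(\vp_0)$ and $\cE(\vp_1)$ are $O(\cE(\vp))$. Moreover $|E^T\vp_1|\le\omega\,\cE(\vp_1)^{1/2}$. So $p$ and $c$ differ from $B_ec_0$ and $c_0-iWB_ec_0$ by $O(\omega\,\cE(\vp)^{1/2})$. Both claims now follow from \eqref{eq:Gamma} and $\|Z_e\|\le t$.
\end{proof}

\subsection{Regrowing a neighbourhood}
Let $o$ be a vertex or half-edge, chosen independently of $G$. We modify $G$ in steps, keeping a list of \emph{exposed} pairs. In each step we select an unexposed half-edge $h$, using only $o$ and the list, and choose $h^*$ uniformly among the other unexposed half-edges. If $h$ and $h^*$ are not already partners, we match them with each other and match their two former partners with each other. We then expose $\{h,h^*\}$. The decision to stop also depends only on $o$ and the list. Call the result $G'$.

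By induction, given $o$ and the list, the current configuration is uniform among those containing the listed pairs. So $G'$ is uniform and independent of $o$, while the list is independent of $G$. Also, $G$ and $G'$ agree away from the exposed half-edges and their partners in $G$.

Consider a step in which $h$ lies at the vertex $u$. Let $e=(x,y)$ be the directed edge \emph{of $G$} that begins with $h^*$. Let $S(e)$ be the set of vertices carrying an exposed half-edge other than $h^*$, or the $G$-partner of such a half-edge. If $x\neq y$ lie outside $S(e)$, then the only change at $x$ is that $e$ is replaced by an edge to $u$. This gives the following rule.

\begin{itemize}
\item[$(\ast)$] Suppose $\Gamma_e\le t$ and $\omega(e,S(e))^2\le1/(8t)$, both computed in $G$. Then Lemma~\ref{lem:decouple}(2) applies to every $\vp$ whose source in $G'$ is supported on $S(e)$, and $c_1=-i\vp(u)$.
\end{itemize}

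Regrowing also gives concentration, in the manner of Chatterjee's method of exchangeable pairs~\cite{Cha}.

\begin{lemma}\label{lem:conc}
Suppose the procedure always changes at most $b$ edges. Let $F(G,o)\in[0,1]$, let $J$ be a positive integer, and let $\cA$ be a set of configurations. Suppose every $G$ within $Jb$ edges of $\cA$ satisfies $\E_oF(G,o)\ge u>0$ and $\E[F(G',o)\mid G]\le u'$. Then $\Pr(\cA)\le(u'/u)^J$.
\end{lemma}

\begin{proof}
Let $\cA_j$ be the set of configurations within $jb$ edges of $\cA$. For $j<J$,
\[
u\Pr(\cA_j)\le\E[\one_{\cA_j}(G')F(G',o)]\le\E[\one_{\cA_{j+1}}(G)F(G',o)]\le u'\Pr(\cA_{j+1}).\qedhere
\]
\end{proof}

\section{A local law at zero}\label{sec:local}

\begin{theorem}\label{thm:local}
The map $\Phi$ has a unique fixed point $\nu_*$ on $(0,\infty)$ under which $\ell$ is integrable. Let $G\sim\cK(n,m)$, and suppose $\eta_n\to0$ and $n\eta_n\to\infty$. Then $\frac1n\tr g_{\eta_n}\to\kappa$ in probability, and whp
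\[
\frac1n\sum_v|(g_\eta)_{vv}|^{5/4}\le C\qquad\text{for all }\eta\in[\eta_n,1].
\]
\end{theorem}

We continue to work with configurations. Let $\mu\ge1$ be a constant upper bound for $\sum_vd_v(d_v-1)/(2m)$, and put $\eps_0=1/(2\mu^2)$. By Lemma~\ref{lem:tight} we can fix $t_0$ such that $\nu_\eta(\ell\ge t_0/10)\le\eps_0/10$ for all $\eta\le1$. Call $G$ \emph{tame} at scale $\eta$ if $q_{t_0}(G)\le\eps_0/2$. For $\eta$ bounded away from zero, local convergence shows that $Z_e$ is asymptotically diagonal with entries distributed as $\nu_\eta$. So $G$ is whp tame at such a scale. The next four lemmas show that tameness improves itself.

\begin{lemma}\label{lem:tails}
Except with probability $O(1/K)$, if $G$ is tame then
\begin{equation}\label{eq:tails}
q_t(G)\le Ct^{-45}\qquad\text{for all }1\le t\le K^{1/50}.
\end{equation}
\end{lemma}

\begin{proof}
Let $t_1\le t\le K^{1/50}$, where $t_1$ is a large constant. Put $L=(\log t)^2$ and $r=4\lceil\log_2\log t\rceil$. Let $o$ be a uniformly random half-edge. Expose its partner, creating an edge $e_0=(x_0,y_0)$ of $G'$. Then regrow a tree of depth $r$ below each of $x_0$ and $y_0$, aborting if a vertex is met twice or has degree greater than $L$. This changes at most $b=8L^{r+1}=t^{o(1)}$ edges. We claim that
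\begin{equation}\label{eq:cond}
\Pr(\Gamma_{e_0}(G')>t\mid G)\le2t^{-46}\qquad\text{whenever }q_{2t_0}(G)\le\eps_0.
\end{equation}

Fix such a $G$. Up to an event of probability $O(be^{-L/2}+b^2L/n)$, we do not abort and the half-edges $h^*$ may be taken to be independent and uniform. The two trees are then Galton--Watson trees with at least two children per vertex, and at most $\mu$ on average. Each leaf is reached through a half-edge $h^*$, which begins a directed edge $e$ of $G$. Call the leaf \emph{good} if $\Gamma_e\le2t_0$ in $G$. By Lemma~\ref{lem:decouple}(1), except with probability $O(b^2\log K/K)$, rule $(\ast)$ applies at every good leaf.

We define two properties recursively. A leaf \emph{is pinned}, and \emph{pins its parent}, if it is good. Any other vertex is pinned if one of its first two children pins it. It pins its parent if all its children are pinned; we do not use this second property for $x_0,y_0$.

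Let $\vp$ have source in $G'$ supported on $\{x_0,y_0\}$, with $\cE(\vp)=1$. At any other vertex $w$ we have $|\sum_{x\sim w}\vp(x)|=\eta|\vp(w)|\le1$. Starting from $(\ast)$, induction on the height $j$ of $w$ gives the following. If $w$ is pinned then $|\vp(w)|\le C(2L)^j$, and if $w$ pins its parent then the same bound holds at the parent. So if $x_0,y_0$ and all their children are pinned, then $\Gamma_{e_0}(G')\lesssim(2L)^{2r+2}$, which is less than $t$.

Let $\alpha_j$ and $\beta_j$ be the probabilities that a vertex of height $j$ is not pinned, and does not pin its parent. Then $\alpha_0=\beta_0\le\eps_0$, while $\alpha_{j+1}\le\beta_j^2$ and $\beta_{j+1}\le\mu\alpha_j$. Thus $\mu^2\alpha_{j+2}\le(\mu^2\alpha_j)^2$, and $\alpha_{r-1},\alpha_r\le2^{-L/2}$. Since $t^{47}\le K^{0.94}$, this proves \eqref{eq:cond}.

Let $\cA$ be the set of tame configurations for which $F_t(B_e)$ has average at least $t^{-45}$, and let $J=\lceil K^{1/20}\rceil$. By Lemma~\ref{lem:stable}, any configuration within $Jb$ edges of $\cA$ has $q_{2t_0}\le\eps_0$ and has average at least $t^{-45}/2$. Lemma~\ref{lem:conc} gives $\Pr(\cA)\le(4/t)^J\le2^{-J}$. A union bound over dyadic $t$ completes the proof.
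\end{proof}

Applying this lemma with $\eta$ fixed and $n\to\infty$ shows that $\nu_\eta(\ell>t)\le Ct^{-45}$ for all $t\ge1$ and $\eta\le1$. Any limit point $\nu_*$ of $\nu_\eta$ as $\eta\to0$ is therefore a fixed point of $\Phi$ on $(0,\infty)$ under which $\ell$ is integrable. By Lemma~\ref{lem:unique} it is the only integrable fixed point on $\HH$. This proves the first assertion of Theorem~\ref{thm:local}.

A single localised eigenvector could produce $n/K$ large entries $g_{vv}$. The next lemma beats this count by a power of $K$.

\begin{lemma}\label{lem:rare}
Except with probability $O(K^{-1/5})$, if \eqref{eq:tails} holds then at most $nK^{-3/2}$ loopless vertices have $|g_{vv}|>CK^{1/50}$.
\end{lemma}

\begin{proof}
Vertices of degree greater than $(\log K)^2$ are too few to matter. Fix $v$ with degree $a\in[3,(\log K)^2]$, regrow its half-edges, and condition on no loop being exposed. The half-edges $h_1^*,\dots,h_a^*$ are then sampled without replacement from those not at $v$. Let $e_1,\dots,e_a$ be the corresponding directed edges of $G$. Put $t=2K^{1/50}$. If $G'$ satisfies \eqref{eq:tails} then $q_t(G)\lesssim K^{-0.9}$ by Lemma~\ref{lem:stable}, so we fix a $G$ with this property.

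Let $S_0$ consist of $v$ and its neighbours in $G$. For $I\subseteq[a]$, let $S_I$ be the union of $S_0$ and the endpoints of the $e_i$, $i\in I$. Put $\eps=1/(10a\sqrt t)$. Call $j\notin I$ \emph{$I$-defective} if $\Gamma_{e_j}>t$ or $\omega(e_j,S_I)>\eps$. Given $(e_i)_{i\in I}$, this has probability $O(K^{-0.9})$.

Consider the natural ordering of $[a]$ and, for each $i<a$, one ordering that begins with $i,a$. Except with probability $O(a^3K^{-1.8})=O(K^{-1.7})$, each of these orderings has at most one index that is defective for the set of its predecessors. We claim that in this case some $j$ satisfies
\begin{equation}\label{eq:free}
\Gamma_{e_j}\le t\qquad\text{and}\qquad\omega(e_j,S_{[a]\setminus\{j\}})^2\le1/(8t).
\end{equation}

Suppose $j=a$ fails. Then $a$ is defective in the natural ordering, so $1,\dots,a-1$ are not. Let $V_0$ be the range of $\Pi_{S_0}$, and let $V_i$ be spanned by the columns of $g$ at the endpoints of $e_i$. By \eqref{eq:angle}, unit vectors from two different spaces among $V_0,\dots,V_{a-1}$ have inner product at most $1/(2a)$ in modulus. So the projection onto their sum is at most twice the sum of the individual projections. If $a$ were not $\{i\}$-defective for any $i<a$, we would have $\Gamma_{e_a}\le t$ and $\omega(e_a,S_{[a-1]})^2\le2a\eps^2\le1/(8t)$, contrary to assumption. So $a$ is defective in an ordering that begins with $i,a$. Since $a\ge3$, the last index of that ordering is not defective, and it satisfies \eqref{eq:free}.

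Apply $(\ast)$ at $e_j$ to the column $\vp$ of the resolvent of $G'$ at $v$. This gives $|\vp(v)|^2\lesssim t\,\cE(\vp)=t\Re\vp(v)$, so $|\vp(v)|\lesssim t$. As $G'$ is uniform, the expected number of offending vertices on the event \eqref{eq:tails} is $O(nK^{-1.7})$. Markov's inequality finishes the proof.
\end{proof}

\begin{lemma}\label{lem:diag}
Except with probability $O(K^{-1/4})$, if \eqref{eq:tails} holds then $|(Z_e)_{12}|\le K^{-1/10}$ for all but a $K^{-1/4}$ fraction of the directed edges.
\end{lemma}

\begin{proof}
Let $e=(x,y)$ and $f=(u,w)$ be distinct random directed edges of $G$. Replace them by $e'=(x,u)$ and $f'=(y,w)$ to obtain $G'$. Then $(G',e',f')$ has the same law as $(G,e,f)$. Put $t=2K^{1/50}$. The probability that $G$ satisfies \eqref{eq:tails} but one of the following fails is $O(K^{-1/2})$:
\[
\Gamma_e\le t,\quad\omega(e,\{u,w\})\le K^{-1/5}\quad\text{in }G;\qquad\Gamma_{f'}\le t,\quad\omega(f',\{x,u\})\le K^{-1/5}\quad\text{in }G'.
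\]
Suppose they all hold, and let $\vp$ be the column at $x$ of the resolvent of $G-e-f=G'-e'-f'$. Apply Lemma~\ref{lem:decouple}(2) to $e$ in $G$, where $c=(1,0)$. This gives $\cE(\vp)=\Re\vp(x)\lesssim t$ and $\vp(y)=(Z_e)_{12}+O(t^{3/2}K^{-1/5})$. Apply it to $f'$ in $G'$, where $c=0$. This gives $\vp(y)=O(t^{3/2}K^{-1/5})$. Now use Markov's inequality.
\end{proof}

Let $\nu(G)$ be the empirical law of the $\zeta_e$. Let $\hat\nu_*$ be the law of $1/(\zeta_1+\dots+\zeta_D)$ with independent $\zeta_i\sim\nu_*$.

\begin{lemma}\label{lem:identify}
For every $\eps>0$ there is $K_0$ such that the following holds for $K_0/n\le\eta\le1/K_0$. Except with probability $O(K^{-1/4})$, if $G$ is tame then $\nu(G)$ is within $\eps$ of $\nu_*$, and the empirical law of the $g_{vv}$ is within $\eps$ of $\hat\nu_*$.
\end{lemma}

\begin{proof}
Here $o(1)$ refers to $K_0\to\infty$. Let $\mathcal G$ be the set of configurations satisfying \eqref{eq:tails} and the conclusion of Lemma~\ref{lem:diag}. Let $G$ be within $\sqrt K$ edges of some $G_0\in\mathcal G$. By Lemma~\ref{lem:stable}(2), the empirical laws of $B_e$ in $G$ and $G_0$ are $o(1)$-close. The map $B_e\mapsto Z_e$ is a homeomorphism of the set of complex symmetric matrices with positive definite real part. Hence, for a random edge of $G$, the variable $\Gamma_e$ is asymptotically tight and $(Z_e)_{12}=o(1)$ in probability. Also $\nu(G)$ is $o(1)$-close to $\nu(G_0)$.

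Let $o$ be a uniformly random half-edge, at the vertex $x$. Regrow all half-edges at $x$, aborting if $d_x>\log K$. Let $e_0$ be the edge of $G'$ that begins with $o$. The other half-edges at $x$ give directed edges $e_j=(x_j,y_j)$ of $G$. Let $t\to\infty$ sufficiently slowly. With probability $1-o(1)$ we have $d_x\le t$, and each $e_j$ has $\Gamma_{e_j}\le t$, $\omega(e_j,S(e_j))\le K^{-1/4}$ and $|(Z_{e_j})_{12}|\le t^{-10}$.

Let $\vp$ be the column at $x$ of the resolvent of $G'-e_0$. By $(\ast)$ we have $\cE(\vp)=\Re\vp(x)\lesssim t$ and $\vp(x_j)=-i\zeta_{e_j}\vp(x)+O(t^{-9})$. Substituting in $\eta\vp(x)+i\sum_j\vp(x_j)=1$ gives
\[
\zeta_{e_0}(G')=\vp(x)=\frac1{\eta+\sum_j\zeta_{e_j}(G)}+o(1).
\]
Thus, given $G$, the law of $\zeta_{e_0}(G')$ is $o(1)$-close to $\Phi\nu(G)$.

Let $\mathcal C$ be the compact set of laws $\nu$ on $\HH$ that satisfy $\nu(\ell>t)\le Ct^{-45}$ for all $t\ge1$ and lie at distance at least $\eps/2$ from $\nu_*$. If $G\in\mathcal G$ and $\nu(G)$ is not within $\eps$ of $\nu_*$, then $\nu(G)$ is $o(1)$-close to $\mathcal C$. Each $\nu\in\mathcal C$ has $\Phi\nu\ne\nu$ by Lemma~\ref{lem:unique}. So there is a Lipschitz function $f:\C\to[0,1]$ with $\int f\,d\nu>\int f\,d\Phi\nu$. Apply Lemma~\ref{lem:conc} with $F=f(\zeta_{e_0})$ and $J=\lceil K^{1/3}\rceil$. By continuity of $\Phi$, we obtain a neighbourhood $\mathcal U$ of $\nu$ with $\Pr(G\in\mathcal G,\ \nu(G)\in\mathcal U)\le e^{-\Omega(K^{1/3})}$. Finitely many such neighbourhoods cover $\mathcal C$. Together with Lemmas~\ref{lem:tails} and~\ref{lem:diag}, this proves the first assertion.

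Now let $o$ be a uniformly random vertex. The same calculation shows that the conditional law of $g_{oo}(G')$ is close to $\hat\nu_*$ whenever $\nu(G)$ is close to $\nu_*$. Applying Lemma~\ref{lem:conc} to finitely many test functions gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Recall that $\nu_*(\ell>t_0/10)\le\eps_0/10$. If $\eps$ is small and $K_0$ is large, the conclusions of Lemmas~\ref{lem:diag} and~\ref{lem:identify} therefore imply $q_{t_0/5}(G)\le\eps_0/2$. By Lemma~\ref{lem:stable}(1), $G$ is then tame at scale $\eta/2$.

Consider the scales $2^j\eta_n\le1/K_0$, $j\ge0$. Whp $G$ is tame at the largest of them. The failure probabilities in the four lemmas have sum $O((n\eta_n)^{-1/5})=o(1)$. So whp all their conclusions hold at all these scales. We may also assume that $G$ is simple.

For $\eta\le\eta'$ we have $|(g_\eta)_{vv}|\le(\eta'/\eta)|(g_{\eta'})_{vv}|$. Following \cite{CMS}, we use this inequality to control very large entries from larger scales. Fix one of our scales $\eta=K/n$. We claim that the fraction of vertices with $|g_{vv}|>t$ is $O(t^{-7/5})$ for every $t\ge1$. For $t\le CK^{1/50}$ this follows from \eqref{eq:tails}. Otherwise take the largest scale $K'/n$ with $C(K'/K)(K')^{1/50}\le t$. If it is the top scale there are no such vertices, since $\|g\|\le2K_0$ at that scale. If not, then $t\lesssim(K')^{51/50}$, and Lemma~\ref{lem:rare} bounds the fraction by $(K')^{-3/2}\lesssim t^{-7/5}$.

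This proves the moment bound at our scales, and the same inequality extends it to all $\eta\in[\eta_n,1]$. Finally, apply Lemma~\ref{lem:identify} at $\eta_n$ with arbitrarily small $\eps$. The empirical law of the $g_{vv}$ tends to $\hat\nu_*$, and uniform integrability gives $\frac1n\tr g_{\eta_n}\to\kappa$.
\end{proof}

\section{Compression by Gaussian vectors}\label{sec:gauss}

We use the following case of \cite[Theorem~1.5]{BH}.

\begin{theorem}[Bourgade and Huang]\label{thm:BH}
Let $s$ be a random Nevanlinna function whose measure is a locally finite counting measure, and whose values have finite moments of all orders. Suppose that for all $z,w_1,\dots,w_p\in\C\setminus\R$ and $F=\prod_{j=1}^ps(w_j)$, where $p\ge0$,
\begin{equation}\label{eq:loop}
\E\big[(1+s(z)^2+s'(z))F\big]+2\sum_j\E\Big[\frac{\partial F}{\partial s(w_j)}\,\partial_{w_j}\frac{s(z)-s(w_j)}{z-w_j}\Big]=0.
\end{equation}
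Then the measure of $s$ is the $\mathrm{Sine}_1$ process of intensity $1/\pi$.
\end{theorem}

\begin{proposition}\label{prop:gauss}
Let $T\to\infty$ along a sequence. Let $\Lambda$ be a random real symmetric matrix, and let $X$ be an independent matrix with $T$ columns and i.i.d.\ centred Gaussian entries. Let $s(z)$ be the trace of the resolvent of the compression of $\Lambda$ to $\ker X^T$. Assume that
\begin{enumerate}
\item $\tr(\Lambda-Tz)^{-1}\to i$ in probability, for each $z\in\C_+$;
\item $\lim_{\eta\to\infty}\limsup_{T\to\infty}\Pr(|s(i\eta)-i|>\eps)=0$, for each $\eps>0$.
\end{enumerate}
Then the functions $s$ are tight, and every subsequential limit satisfies the hypotheses of Theorem~\ref{thm:BH}.
\end{proposition}

\begin{proof}
We may take $\Lambda$ diagonal, and give the entries of $X$ variance $T$. After changing $\Lambda$ on an event of probability $o(1)$, the convergence in (1) is deterministic and locally uniform. Write
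\[
\bR(z)=\begin{pmatrix}\Lambda-z&X\\X^T&0\end{pmatrix}^{-1}=\begin{pmatrix}R&U\\U^T&Y\end{pmatrix},\qquad P=\begin{pmatrix}I&0\\0&0\end{pmatrix},\qquad b(z)=\tr Y.
\]
Then $s=\tr R$ and $\bR(z)-\bR(w)=(z-w)\bR(z)P\bR(w)$. In particular, with $\eta=\Im z$, we have $\Im\bR=\eta\bR^*P\bR=\eta\bR P\bR^*$, so $b$ is a Nevanlinna function. Integration by parts will give the loop equations with $b$ in place of some of the factors $s$. The main task is to prove that $b=s$ in the limit.

\medskip\noindent\textbf{Step 1: Norm bounds.}
By (1), at least $3T$ eigenvalues of $\Lambda$ lie in $[-5T,5T]$. Let $X_0$ consist of $3T$ corresponding rows of $X$. The variable $\varrho=1+T/\smin(X_0)$ is $O(1)$ outside an event of probability $e^{-\Omega(T)}$, and each of its moments is bounded for large $T$. All bounds below hold up to a power of $\varrho$. So integration by parts is justified, and the exceptional event contributes $o(1)$ to each expectation. We omit it.

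Solving these $3T$ rows of the equation for $\bR$ gives $(I-P)\bR=L_1P\bR+L_2$, where $\|L_1\|\lesssim1$, $\|L_2\|\lesssim1/T$ and $L_2$ has rank at most $T$. Using this identity, its transpose and the formula for $\Im\bR$, we find for $z$ fixed and any matrix $\mathbf C$ that
\begin{equation}\label{eq:norms}
\|\bR\|\lesssim\frac1\eta,\qquad\hs\bR^2\lesssim\frac{\Im s}\eta+\frac1T,\qquad\hs{\mathbf C\bR}\lesssim\hs{\mathbf C\bR P}+\frac{\|\mathbf C\|}{\sqrt T}.
\end{equation}

Let $\nabla$ be the gradient in $X$, and write $\langle M,M'\rangle=\tr M^TM'$. We have $\partial\bR_{pq}/\partial X_{\alpha j}=-\bR_{p\alpha}\bR_{jq}-\bR_{pj}\bR_{\alpha q}$, so $\nabla s=-2RU$ and $\nabla b=-2UY$. For a test function $F$, integrating by parts in the identity $\langle X,U\rangle=T$ gives
\begin{equation}\label{eq:ibp1}
\E[F(1+sb+b')]=\E\langle\nabla F,U\rangle.
\end{equation}

\medskip\noindent\textbf{Step 2: One resolvent.}
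In this step and the next, $z=i\eta$ with $\eta$ large. We let $T\to\infty$ first and omit terms that vanish in that limit; $o(\cdot)$ then refers to $\eta\to\infty$. Wherever $s$ is bounded, \eqref{eq:norms} gives
\[
\hs U\lesssim\eta^{-1/2},\qquad|b'|\lesssim\eta^{-1},\qquad\hs{\nabla s},\ \hs{\nabla b}\lesssim\eta^{-3/2}.
\]
In \eqref{eq:ibp1}, take $F=\overline{(1+sb)}/(1+|b|^2)$ times a smooth cutoff keeping $s$ near $i$. Together with (2), this shows that $b(i\eta)\to i$ in probability. By normality, $\eta s'(i\eta)$ and $\eta b'(i\eta)$ also tend to zero in probability.

Let $\chi\in[0,1]$ be a smooth function of $(s,b)$ that equals $1$ if $|s-i|,|b-i|\le1/20$, and vanishes unless $|s-i|,|b-i|\le1/10$. Put $\nc\Xi=(\E\chi^2|\Xi|^2)^{1/2}$. We have just shown that
\begin{equation}\label{eq:soft}
\nc{b'-s'}=o(1/\eta).
\end{equation}

For $|\beta-i|\le1/2$ let $Q_\beta=T(\Lambda-z-T\beta)^{-1}$ and $\tau_\beta=\tr Q_\beta R$. Then $\|Q_\beta\|\le2$. By (1), uniformly in $\beta,\beta'$, we have $\frac1T\tr Q_\beta\to i$ and $\frac1T\tr Q_\beta Q_{\beta'}\to0$. Let $Q$ be $I$ or $Q_\beta$. Multiply the identity $(\Lambda-z)R+XU^T=I$ by $QQ_b$, take the trace and integrate by parts. For $F$ supported where $\chi$ is, this gives
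\[
\E\big[F\big(\tr QR-\tfrac1T\tr QQ_b\big)\big]=\E\big[F\langle U,QQ_bU\rangle-F\langle\nabla b,QQ_b^2U\rangle-\langle\nabla F,QQ_bU\rangle\big].
\]
By this and \eqref{eq:ibp1}, each $\Xi\in\{1+sb,\ s-i,\ \tau_\beta\}$ satisfies
\[
|\E F\Xi|\lesssim\eta^{-1}\E|F|+\eta^{-1/2}\E\hs{\nabla F},\qquad\hs{\nabla\Xi}\lesssim\eta^{-3/2}.
\]
Taking $F=\chi^2\bar\Xi$ gives $\nc\Xi\lesssim1/\eta$. Since $\tau_\beta$ is holomorphic in $\beta$, Cauchy's formula lets us substitute $\beta=b$. Therefore
\begin{equation}\label{eq:hard}
\nc{s-i}+\nc{b-i}+\nc{\tau_b}\lesssim1/\eta.
\end{equation}

\medskip\noindent\textbf{Step 3: Two resolvents.}
We now use a two-resolvent estimate of the kind introduced for eigenstate thermalisation in \cite{CES}. Let $\mathbf J=I-2P$. For $w\in\{z,\bar z\}$ let $\bM=\bR(z)\mathbf J\bR(w)$. Let $a_1,a_2$ be the traces of its diagonal blocks, and let $M$ be its upper right block. Put $\Theta=\tr(\Im\bR\,\mathbf J\,\Im\bR\,\mathbf J)$, where $\bR=\bR(z)$. Then $\Theta=\eta^2\hs{P\bM P}^2$ for either choice of $w$, and
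\begin{equation}\label{eq:Theta}
2\Theta=(a_2-a_1)|_{w=\bar z}-\Re(a_2-a_1)|_{w=z}.
\end{equation}
Put $\Psi=\eta^{-1}(\E\chi^2\Theta)^{1/2}$. By \eqref{eq:norms} we have $\E\chi^2\hs M^2\lesssim\Psi^2$, and also $\hs M\lesssim\eta^{-3/2}$ on the support of $\chi$. Integrating by parts in the identity $\langle X,M\rangle=b(w)$ gives
\begin{equation}\label{eq:ibp2}
\E\big[F(s(z)a_2+b(w)a_1)\big]=\E\big[\langle\nabla F,M\rangle-F\langle U(z)+U(w),M\rangle\big],
\end{equation}
where we have omitted the term $\E[Fb(w)]/T$. In particular, $F=\chi^2/s$ gives
\begin{equation}\label{eq:ibp3}
\E[\chi^2a_2]=-\E[\chi^2a_1b(w)/s]+O(\eta^{-1/2}\Psi).
\end{equation}

First let $w=\bar z$. Then $a_1=\Im(b-s)/\eta$, so \eqref{eq:hard} gives $\nc{a_1}\lesssim\eta^{-2}$ and $\nc{1+\bar b/s}\lesssim\eta^{-1}$. By \eqref{eq:ibp3}, $\E[\chi^2(a_2-a_1)]=O(\eta^{-3}+\eta^{-1/2}\Psi)$.

Now let $w=z$. Then $a_1=b'-s'$, so $\nc{a_1}=o(1/\eta)$ by \eqref{eq:soft}. Take $F=\chi^2\bar a_2/s$ in \eqref{eq:ibp2}. As $\hs{\nabla a_2}\lesssim\eta^{-5/2}$, we obtain
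\[
\nc{a_2}^2\lesssim(\nc{a_1}+\eta^{-2})\nc{a_2}+\eta^{-4},
\]
so $\nc{a_2}=o(1/\eta)$. Next, the upper left block $\bM_{11}$ satisfies $(\Lambda-z)\bM_{11}+XM^T=-R$. Multiply by $\chi^2Q_b$, take the trace and integrate by parts. Omitting the term $\E[\chi^2\tau_b]/T$, this gives
\[
\E[\chi^2(a_1-\tau_ba_2)]=\E\big[2\chi^2\langle Q_bU,M\rangle-\chi^2\langle\nabla b,Q_b^2M\rangle-\langle\nabla\chi^2,Q_bM\rangle\big]=O(\eta^{-1/2}\Psi).
\]
By \eqref{eq:hard}, $\E[\chi^2a_1]=o(\eta^{-2})+O(\eta^{-1/2}\Psi)$. By \eqref{eq:ibp3} and \eqref{eq:hard}, the same estimate holds for $\E[\chi^2a_2]$.

Substituting both cases in \eqref{eq:Theta} gives $\eta^2\Psi^2\le o(\eta^{-2})+O(\eta^{-1/2}\Psi)$. Hence
\begin{equation}\label{eq:ETH}
\E[\chi^2\Theta]=o(\eta^{-2}).
\end{equation}

\medskip\noindent\textbf{Step 4: The limits of $b$ and $s$ agree.}
Let $u_j$ be orthonormal eigenvectors of the compression, with eigenvalues $\mu_j$. Define $r_j\in\R^T$ by $(\Lambda-\mu_j)u_j+Xr_j=0$. Then $\bR(z)(u_j,0)=(u_j,r_j)/(\mu_j-z)$. It follows that $U(z)=\sum_ju_jr_j^T/(\mu_j-z)+X(X^TX)^{-1}$, so the measure of $b$ is $\sum_j|r_j|^2\delta_{\mu_j}$. Keeping only the diagonal entries of $P\bR\mathbf J\bR^*P$ in the basis $(u_j)$, we also get
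\[
\sum_{|\mu_j|\le\eta}(|r_j|^2-1)^2\le4\eta^2\Theta.
\]
The left side is increasing in $\eta$. By \eqref{eq:ETH} it therefore tends to zero in probability as $T\to\infty$, for every fixed $\eta$.

By (2) and Step~2 the pairs $(s,b)$ are tight. In any subsequential limit $s$ and $b$ have the same measure, which is a counting measure. So $b-s$ is an affine function. It tends to zero in probability along $i\eta$, and hence $b=s$.

\medskip\noindent\textbf{Step 5: The loop equations.}
Let $F$ be a smooth compactly supported function of $s(w_1),\dots,s(w_p)$. Multiply it by a smooth cutoff in $b(i)$ that equals $1$ on a neighbourhood of all values of $s(i)$ compatible with $F\ne0$. Use the product in \eqref{eq:ibp1}, noting that
\[
\langle\nabla s(w),U(z)\rangle=-2\,\partial_w\frac{b(z)-b(w)}{z-w}.
\]
All integrands are bounded, by \eqref{eq:norms}. The derivative of the cutoff contributes only on an event whose probability tends to zero, by Step~4. So the limit satisfies \eqref{eq:loop} for this $F$, where $s(w_j)$ and $s(\bar w_j)$ are treated as separate variables.

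It remains to bound the moments of the limit, which we do as in \cite{BMP}. Fix $z$ and $p\ge1$, and put $x=|s(z)|^2$ and $y=(1+x)^p(1+\eps x)^{-p-2}$. By bounded convergence, \eqref{eq:loop} holds for $F=\overline{s(z)}^2y$. The derivative $s'(z)$ and the differentiated quotients in \eqref{eq:loop} are $O_z(|s(z)|)$. Hence $\E[(1+x)^2y]\le C_{p,z}\E[(1+x)^{3/2}y]$, which bounds the left side uniformly in $\eps$. Letting $\eps\to0$ shows that $s(z)$ has all moments. Dominated convergence now extends \eqref{eq:loop} to polynomial $F$.
\end{proof}

\section{Extracting high-degree vertices}\label{sec:extract}

For $G\sim\cK(n,m)$ put $R_G(z)=(\kappa nA-z)^{-1}$ and $s_G=\tr R_G$. Then $\kappa nR_G(iK)=ig_{K/(\kappa n)}$. Theorem~\ref{thm:local} and the standard facts about Nevanlinna functions have the following consequences, for each $z\in\C_+$.
\begin{itemize}
\item[(A)] If $K_n\to\infty$ and $K_n=o(n)$, then $s_G(K_nz)\to i$ in probability. Equivalently, $s_G(Kz)\to i$ in probability as $n\to\infty$ and then $K\to\infty$.
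\item[(B)] The quantity $\frac1n\sum_v|nR_G(z)_{vv}|^{5/4}$ is bounded in probability.
\end{itemize}

Fix $T$ and $\Delta$, and build $G$ from $H$ as in Lemma~\ref{lem:insert}. Let $n'=n-T$, let $\Lambda$ be $\kappa n$ times the adjacency matrix of $H$, and let $R=(\Lambda-z)^{-1}$. Properties (A) and (B) hold for $R$ as well. Let $x_1,\dots,x_T\in\R^{n'}$ be the new columns of the adjacency matrix, multiplied by $\sqrt{n'/\Delta}$. Write
\[
x_j=\sqrt\Delta\,\be+\mathring x_j,\qquad\be=(1,\dots,1)/\sqrt{n'}.
\]
Thus $\mathring x_j$ is a normalised sum of $\Delta$ independent copies of $\sqrt{n'}\one_v-\be$. This vector is centred and has covariance $I-\be\be^T$.

Let $Q$ be a complex symmetric matrix, depending only on $H$, for which $\|Q\|$ and $\frac1{n'}\sum_v|n'Q_{vv}|^{5/4}$ are at most $C_1$. Then, given $H$,
\begin{equation}\label{eq:quad}
\E\big|\mathring x_j^TQ\mathring x_l-\one_{j=l}(\tr Q-\be^TQ\be)\big|\lesssim\hs Q+O_{C_1}(\Delta^{-1/5}).
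\end{equation}
Indeed, the terms involving two different summands have total second moment $O(\hs Q^2)$. The remaining terms form an average of $\Delta$ independent variables with bounded $5/4$-th moments, to which the von Bahr--Esseen inequality~\cite{vBE} applies.

The mean $\sqrt\Delta\,\be$ of a new column is large, so we must first show that the eigenvectors near zero do not see it. One high-degree vertex suffices for this.

\begin{lemma}\label{lem:mean}
For $G\sim\cK(n,m)$ and fixed $z\in\C_+$, we have $\frac1n\sum_{u,v}R_G(z)_{uv}\to0$ in probability.
\end{lemma}

\begin{proof}
Take $T=1$ and $z=iK$. Put $\gamma=\be^TR\be$, $\xi_1=\be^TR\mathring x_1$ and $\xi_2=\mathring x_1^TR\mathring x_1+\eps_nz$, where $\eps_n=n'/(\Delta\kappa^2n^2)$. By the Schur complement formula, the quantity in the lemma equals $\gamma^++o(1)$, where
\[
\gamma^+=\gamma-\frac{(\be^TRx_1)^2}{x_1^TRx_1+\eps_nz}=\frac{\gamma\xi_2-\xi_1^2}{\Delta\gamma+2\sqrt\Delta\,\xi_1+\xi_2}.
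\]
We have $|\gamma|\le1/K$, $\E[|\xi_1|^2\mid H]\le\|R\be\|^2=\Im\gamma/K$ and $\hs R^2=\Im\tr R/K$. Given $\eps>0$, choose $K$ large. By (A), (B) and \eqref{eq:quad}, for all large $\Delta$ and then all large $n$, we have $|\xi_1|^2\le|\gamma|/100$ and $|\xi_2-i|\le1/20$ with probability at least $1-\eps$. Since $\Im\gamma\ge0$, the denominator then has modulus at least $(\Delta|\gamma|+1)/2$, and $|\gamma^+|\le3/\Delta$.

By Lemma~\ref{lem:insert}, the limiting behaviour of $G$ does not depend on $\Delta$, which we may take arbitrarily large. The quantity in the lemma is a Nevanlinna function of $z$, so smallness at $iK$ implies smallness at any fixed point. Finally let $\eps\to0$.
\end{proof}

\begin{lemma}\label{lem:transfer}
Fix $T$. Let $X$ be a standard Gaussian $n'\times T$ matrix independent of $H$, and let $s$ be the trace of the resolvent of the compression of $\Lambda$ to $\ker X^T$. As $n\to\infty$ and then $\Delta\to\infty$, one can couple $s_G$ and $s$ so that $s_G-s\to0$ in probability, locally uniformly on $\C_+$.
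\end{lemma}

\begin{proof}
Let $M_\Delta(z)=(x_j^TR(z)x_l)_{j,l}$ and $M(z)=X^TR(z)X$. With $\eps_n$ as above, taking Schur complements gives
\begin{equation}\label{eq:schur}
s_G=\tr R-\partial_z\log\det(M_\Delta+\eps_nzI),\qquad s=\tr R-\partial_z\log\det M.
\end{equation}
By Lemma~\ref{lem:mean} applied to $H$, both $\be^TR\be$ and $\|R\be\|$ tend to zero. So we may replace $x_j$ by $\mathring x_j$ in $M_\Delta$.

Let $L\ge2|z|$, and let $\Pi$ be the spectral projection of $\Lambda$ for $[-L,L]$. Then $\Pi\le2L\Im R(iL)$. So the rank of $\Pi$ and $\frac1{n'}\sum_v(n'\Pi_{vv})^{5/4}$ are bounded in probability, and $\|\Pi\be\|\to0$. The summands of $\Pi\mathring x_j$ thus have bounded dimension, bounded moments of order $5/2$, and covariance $\Pi+o(1)$. By Lyapunov's theorem we can couple them with $X$, given $H$, so that $\Pi\mathring x_j-\Pi X_j\to0$ in probability as $\Delta\to\infty$. Here $X_j$ is the $j$th column of $X$. The contributions of $\Pi R$ to $M_\Delta$ and $M$ then agree in the limit.

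The remaining part $Q=(I-\Pi)R(z)$ satisfies $\hs Q^2\lesssim\Im\tr R(iL)/L$. Its diagonal satisfies (B), since $|(\Pi R)_{vv}|\le\Pi_{vv}/\Im z$. By \eqref{eq:quad} and its Gaussian counterpart, its contributions to $M_\Delta$ and $M$ both equal $(\tr Q)I$ up to errors of order $L^{-1/2}$ in probability. Letting $L\to\infty$ slowly gives $M_\Delta(z)-M(z)\to0$ in probability. By normality the convergence is locally uniform.

By (A), for large $L$ the rank of $\Pi$ is at least $T$ with probability close to $1$. Since $\Im M(z)\ge c_{L,z}X^T\Pi X$ with $c_{L,z}>0$, the norm of $M(z)^{-1}$ is bounded in probability. The lemma now follows from \eqref{eq:schur}.
\end{proof}

\section{Finishing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:sine}]
By Lemmas~\ref{lem:insert} and~\ref{lem:transfer} and a diagonal argument, we can choose $T_n\to\infty$ and $\Delta_n$, with $T_n\Delta_n=o(n)$, so that the following holds. Let $s$ be the Gaussian compression of Lemma~\ref{lem:transfer}, built from $H\sim\cK(n-T_n,m-T_n\Delta_n)$. Then $s$ can be coupled with $s_G$, for $G\sim\cK(n,m)$, so that $s_G-s\to0$ locally uniformly in probability.

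Property (A) for $H$ gives hypothesis (1) of Proposition~\ref{prop:gauss}. Property (A) for $G$ gives hypothesis (2). So $s_G$ is tight, and by Theorem~\ref{thm:BH} the measure of every subsequential limit is the $\mathrm{Sine}_1$ process. The measure of $s_G$ is $\sum_j\delta_{\kappa n\lambda_j}$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Whp the $k$-core has $\Theta(n)$ vertices and average degree $\E D+o(1)$~\cite{PSW}. Given its vertex set $V$ and its number of edges $m$, it has distribution $\cK(|V|,m)$; see \cite[Section~6]{FKSS}. So Theorem~\ref{thm:sine} applies. Almost surely $\mathrm{Sine}_1$ has no point at $\pm t$. Hence $\Pr(\kappa|V|\smin>t)$ tends to the probability that $\mathrm{Sine}_1$ has no point in $[-t,t]$. This probability is $\det(I-\mathsf S_t)$ by \cite{Gau}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:det}]
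The number of eigenvalues in $[-\eta,\eta]$ is at most $2\eta\Re\tr g_\eta$. By Theorem~\ref{thm:local}, whp it is $O(n\eta)$ for all $\eta\in[(\log n)/n,1]$. By Theorem~\ref{thm:sine}, whp $\smin\ge n^{-2}$. So the eigenvalues in $[-\eps,\eps]$ contribute $O(\eps\log(1/\eps))+o(1)$ to $\frac1n\sum_j|\log|\lambda_j||$. Since also $\tr A^2=2m=O(n)$, the function $\log|x|$ is uniformly integrable for the empirical spectral measures, which converge weakly to $\mu_\theta$.
\end{proof}

\begin{remark}\label{rem:tight}
The order of $\smin$ can be obtained without Theorem~\ref{thm:BH}. Property (A) shows that $n\smin$ is bounded in probability. For the lower bound, let $j$ be the mass at zero of the measure of a subsequential limit $s$ of $s_G$. Multiply the first loop equation $\E[1+s(iy)^2+s'(iy)]=0$ by $y^2$ and let $y\to0$. Since $y|s(iy)|\le|s(i)|$ for $y\le1$, dominated convergence gives $\E[j^2+j]=0$. So no limit has a point at zero, and $1/(n\smin)$ is bounded in probability.
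\end{remark}

\end{document}
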